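# Fluctuations around the circular law for real matrices: $H^1$ test functions and four moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the central limit theorem for linear eigenvalue statistics of a non-Hermitian matrix with real i.i.d. entries under the two conditions that appear in the limiting variance: the entries have a finite fourth moment, and the test function lies in $H^1$. Its support may meet the real axis and the spectral edge. The theorem holds on all of $H^1$ if the entry distribution is not singular. For an arbitrary distribution it holds for every Hölder continuous function in $H^1$, and for discrete distributions continuity alone does not suffice. The theorem of Cipolloni, Erdős and Schröder required all moments and $2+\delta$ derivatives. The main tool is a comparison inequality with the Ginibre ensemble whose additive error is smaller than any power of the dimension.

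## 1. Introduction

Let $X$ be an $n\times n$ matrix whose entries are independent copies of $n^{-1/2}\chi$, where $\chi$ is real, centred and of unit variance, and let $\sigma_1,\dots,\sigma_n$ be its eigenvalues. The circular law [21, 22] gives the leading term of $\sum_if(\sigma_i)$. Cipolloni, Erdős and Schröder [7] showed that the fluctuation of this sum is Gaussian and of order one, provided that $\chi$ has all moments and $f\in H^{2+\delta}$. Their limiting variance involves only four moments of $\chi$ and one derivative of $f$. We prove the central limit theorem (CLT) at these two endpoints simultaneously.

Before [7], the real case was known for analytic $f$ [15] and under four moment matching with the Gaussian [13, 23]. For complex entries the $H^{2+\delta}$ theorem is in [6], and a mesoscopic version in the bulk is in [8]. For the complex Ginibre ensemble one derivative suffices [16, 14]. Recently Cipolloni, Erdős and Kolupaiev studied indicator functions. They proved hyperuniformity [4] and, for complex entries with a density and all moments, the asymptotics of the number variance in a bulk domain [5].

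As in Rider and Virág [16], the CLT extends to $H^1$ once the fluctuation is bounded by $\|\nabla f\|_{L^2}$. This bound must hold on all scales, including those below the eigenvalue spacing, and it may not lose even a logarithm. An entrywise comparison such as [23] has an additive error which is far too large for this purpose. We use three observations to make the comparison multiplicative.

First, the expectation of a product of log-determinants is very smooth as a function of one matrix entry. Its derivatives of every order are bounded by the same power of $n$. By interpolation, each derivative of $\mathbf EF^2$, for a linear statistic $F$, is then controlled by $\mathbf EF^2$ itself for nearby ensembles. Small error terms thus become small *relative* errors.

Second, a spectral statistic is invariant under orthogonal conjugation, although the law of $X$ is not. The resulting identities remove the third cumulant. They also turn the fourth cumulant into a random dilation and an exponential tilt, both of which can be compensated.

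Third, the few large entries allowed by a fourth moment assumption can be kept fixed until the rest of the matrix is Gaussian. At that point they only change the density by a factor close to one.

Several tools are borrowed. We use the cumulant expansion [11], and our iteration is related to the self-consistent and iterated comparisons in [12, 19]. Finite differences are also used to control derivatives of comparison errors in [5]. Section 6 adapts geometric ideas of Rudelson and Vershynin [17, 18] and the negative second moment identity of [22]. The Gaussian representation of a spherical integral in Lemma 5.3 is in the spirit of [10]. See [3] for a different use of invariance identities in universality. The limit for smooth $f$ and bounded entries is taken from [7].

### Notations and conventions

We write $\mathbf D$ for the unit disk and $G$ for a real Ginibre matrix with entries of variance $1/n$, independent of everything else. We set $\operatorname{Tr}f(Y):=\sum_if(\sigma_i(Y))$. The operator norm, the Hilbert–Schmidt norm and the sum of the absolute values of the entries are $\|Y\|$, $\|Y\|_2$ and $\|Y\|_1$. The matrix units are $E_{ab}$. The function $f_r$ is the convolution of $f$ with a smooth radial probability density rescaled to the disk of radius $r$.

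Constants in $\lesssim$ and $O(\cdot)$ may depend on the law of $\chi$ and on all parameters called fixed. The letter $D$ denotes an arbitrarily large fixed number. An event holds *with very high probability* if its probability is at least $1-n^{-D}$ for every $D$ and all large $n$.

## 2. Main results

**Assumption 2.1.** The variable $\chi$ is real, $\mathbf E\chi=0$, $\mathbf E\chi^2=1$ and $\mathbf E\chi^4<\infty$. We set $\kappa_4:=\mathbf E\chi^4-3$.

We say that $\chi$ has a *Hölder component* if its law dominates a non-zero measure $\mu_1$ with $\mu_1([x,x+r])\le Cr^c$ for some $c,C>0$ and all $x,r$. This holds whenever the law has a non-zero absolutely continuous part.

A function $f\in H^1(\mathbf C)$ is evaluated at a point as the limit of its averages over small disks. The limit exists outside a set of Hausdorff dimension zero, and on that set we put $f=0$. We centre by the Ginibre expectation, which is explicit (see Appendix A):
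$$m_n(f):=\mathbf E\operatorname{Tr}f(G),\qquad F_f(Y):=\operatorname{Tr}f(Y)-m_n(f).$$
Let $f_{\rm s}(z):=(f(z)+f(\bar z))/2$, and let $\widehat{f_{\rm s}}(k)$ be the Fourier coefficients of its trace on $\partial\mathbf D$. Define
$$b(f):=-\frac1\pi\int_{\mathbf D}f(z)(2|z|^2-1)\,d^2z,$$
$$V_f:=\frac1{2\pi}\int_{\mathbf D}|\nabla f_{\rm s}|^2d^2z+\sum_{k\in\mathbf Z}|k||\widehat{f_{\rm s}}(k)|^2+\kappa_4\Big(\frac1\pi\int_{\mathbf D}f\,d^2z-\widehat{f_{\rm s}}(0)\Big)^2 .$$
Both are continuous on $H^1$.

**Theorem 2.2 (Central limit theorem in $H^1$).** Let $X$ satisfy Assumption 2.1, and let $f\in H^1(\mathbf C)$ be real-valued and compactly supported. Suppose that at least one of the following holds:

(a) $\chi$ has a Hölder component;

(b) $f$ is Hölder continuous with some positive exponent.

Then
$$\sum_{i=1}^nf(\sigma_i)-m_n(f)\Longrightarrow\mathcal N\big(\kappa_4b(f),V_f\big).\tag{2.1}$$

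Behind this theorem is a form of the local circular law without any $n^\xi$ or logarithmic loss. It holds at every location and on every polynomial scale.

**Theorem 2.3 (Uniform fluctuation bound).** Let $X$ satisfy Assumption 2.1 and fix $R,K_1>0$. Let $\mathcal F_n$ be the set of smooth real $f$ supported in $\{|z|\le R\}$ with $\|\nabla f\|_{L^2}\le1$ and $\|f\|_{C^2}\le n^{K_1}$. Then
$$\lim_{M\to\infty}\limsup_{n\to\infty}\sup_{f\in\mathcal F_n}\mathbf P\big(|F_f(X)|>M\big)=0 .$$

The alternative in Theorem 2.2 cannot simply be omitted.

**Proposition 2.4 (Discrete entries).** If $\chi$ satisfies Assumption 2.1 and takes countably many values, then there is a continuous, compactly supported $f\in H^1(\mathbf C)$ for which $F_f(X)$ is not tight.

**Remark 2.5.**

(i) Case (b) contains $H^s$ for every $s>1$, for every entry distribution, including random signs.

(ii) Joint convergence, and convergence for complex-valued $f$, follow by the Cramér–Wold device.

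**Remark 2.6 (Comparison with [7]).** Under the hypotheses of [7] one has $\mathbf E\operatorname{Tr}f(X)=m_n(f)+\kappa_4b(f)+o(1)$, so (2.1) is then the convergence in distribution proved there. That paper also proves convergence of moments with a rate. Under our hypotheses we claim only convergence in distribution.

## 3. Proof strategy

For $f\in C_c^2(\mathbf C)$ we have Girko's formula
$$\operatorname{Tr}f(Y)=\frac1{2\pi}\int\Delta f(z)\log|\det(z-Y)|\,d^2z .\tag{3.1}$$
Besides standard concentration inequalities and the Ginibre correlation functions recalled in Appendix A, we use the following results.

* **(I1)** [7, Theorem 2.2]. If $\chi$ has all moments and $f\in C_c^\infty$, then (2.1) holds, with convergence of all moments.
* **(I2)** [21]. Under Assumption 2.1 the circular law holds. Moreover, for all $D,R$ there is $B$ such that $\sup_{|z|\le R}\mathbf P(\|(X-z)^{-1}\|\ge n^B)\lesssim n^{-D}$.
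* **(I3)** [1, Corollary 3.12 and Remark 3.13]. If $W$ has independent centred entries, bounded by $\sigma_*$ and of variance at most $(1+o(1))/n$, then $\mathbf P(\|W\|>4+t)\le2ne^{-ct^2/\sigma_*^2}$.

The comparison is carried out for a slightly smoothed matrix whose large entries are frozen. Set $\epsilon:=10^{-3}$ and $\gamma:=10^{-5}$. Fix $K\ge10$ and a sequence $\tau=\tau_n\to0$ with $\tau\ge n^{-1/2}$.

**Definition 3.1.** A *regularised matrix* is $Z=A_0+n^{-1/2}\Xi+n^{-K}G$ with the following properties.

1. $A_0=\sum_js_jE_{a_jb_j}$ is deterministic and has at most $n^{4\epsilon}$ terms. All the indices $a_j,b_j$ are distinct, and $\mathsf s:=\sum_js_j^4\le\tau$. We write $S_0$ for the set of these indices and $P_0:=\{(a_j,b_j)\}_j$.
2. $\Xi$ vanishes on $P_0$. Its other entries are i.i.d. copies of a variable $\xi$ with $|\xi|\le n^{1/2-\epsilon}$, $|\mathbf E\xi|\le n^{-5/4}$ and $|\mathbf E\xi^4-3-\kappa_4|\le\tau$.
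3. The number $\varsigma^2:=\mathbf E\xi^2+n^{-2K}$ satisfies $|n\varsigma^2+\sum_js_j^2-n|\le\tau$.

In particular $\|A_0\|\to0$, $\sum_js_j^2\le n^{2\epsilon}$ and $\varsigma^2=1+O(n^{2\epsilon-1})$.

We need three statistics of the singular values. Let $t_j:=s_j/\varsigma^2$. Define $g_1,g_2,g_3$ by multiplying
$$x,\qquad x^2-4x,\qquad\frac n2(1-\varsigma^{-2})x-\frac12\sum_j\log\Big(1-\frac{t_j^2x}{(1+t_j^2)^2}\Big)$$
by a fixed function in $C_c^\infty(\mathbf R)$ equal to one on $[0,100]$. By properties 1 and 3, $g_3$ and each of its derivatives are $O(\tau)$. Put
$$T_i(Y):=\operatorname{Tr}g_i(YY^t)-\mathbf E\operatorname{Tr}g_i(GG^t).$$
For all $Y$, all fixed $j\ge1$ and all rank one matrices $B_1,\dots,B_j$ of norm one,
$$\|\nabla T_i(Y)\|+|\partial_{B_1}\cdots\partial_{B_j}T_i(Y)|+|\partial_uT_i(e^{u/n}Y)|\lesssim1,\tag{3.2}$$
and for $T_3$ the bound is $O(\tau)$. For the middle term, write $\operatorname{Tr}g(YY^t)=\frac12\operatorname{Tr}g(H^2)$ with $H$ the Hermitisation of $Y$, and use Fourier inversion and Duhamel's formula. The other two terms are computed directly.

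A *weight* is a function $w=\mathsf w(T_1,T_2,T_3)$ with a fixed $0\le\mathsf w\in C_c^\infty(\mathbf R^3)$. A test function, possibly depending on $n$, is *admissible* if it is real, smooth, supported in a fixed disk, and satisfies $\|f\|_{C^2}\le n^K$.

**Proposition 3.2 (Ginibre variance).** The mean eigenvalue counting measure of $G$ is bounded by $C(n\,d^2z+\sqrt n\,dx|_{\mathbf R})$. For real $f\in C_c^\infty(\mathbf C)$,
$$\mathbf EF_f(G)^2\lesssim\min\big\{\|\nabla f\|_{L^2(\mathbf C)}^2,\ n\|f\|_{L^2(\mathbf C)}^2+\sqrt n\,\|f\|_{L^2(\mathbf R)}^2\big\}.$$

**Proposition 3.3 (Comparison).** Fix a weight $w$ and an integer $k\ge0$. Let $u\sim\mathcal N(0,1)$ and $u'\sim\mathcal N(0,1+\kappa_4/4)$ be independent of the matrices. With $\Psi:=F_f^kw$, the following hold uniformly in regularised $Z$ and admissible $f$.

(i) $\mathbf ET_i(Z)^2\lesssim1$ for $i=1,2,3$.

(ii) If $k$ is even, then
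$$\mathbf E\Psi(e^{u/n}Z)\lesssim\mathbf EF_f(G)^k+n^{-D},\tag{3.3}$$
$$\mathbf E\Psi(Z)\lesssim n^{1/20}\,\mathbf EF_f(G)^k+n^{-D}.\tag{3.4}$$

(iii) If $\mathbf EF_f(G)^{2k}\lesssim1$, then
$$\mathbf E\Psi(e^{u/n}Z)=\mathbf E\Big[\big(F_f^k\,\mathsf w(T_1,T_2,0)\,e^{\kappa_4T_2/4-\kappa_4^2/8}\big)(e^{u'/n}G)\Big]+o(1).$$

The proof of Proposition 3.3 runs over a larger family of ensembles. A *configuration of level $m$* is a triple $\mathfrak a=(S,P,A)$, where $S_0\subset S\subset\{1,\dots,n\}$, $P\subset S\times S$, the real matrix $A$ is supported in $S\times S$, and
$$|S\setminus S_0|\le2m,\qquad|P\setminus P_0|\le m,\qquad\|A-A_0\|_1\le mn^{-\gamma}.$$
Let $\mathcal A_m$ be the set of these triples. Let $\xi^0$ be a standard Gaussian conditioned on $[-n^{1/4},n^{1/4}]$ and rescaled so that $\mathbf E(\xi^0)^2=\mathbf E\xi^2$. For $\theta\in[0,1]$ put
$$Z_{\theta,\mathfrak a}:=A+n^{-1/2}\Xi+n^{-K}G,$$
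where now $\Xi$ vanishes on $P$ and has i.i.d. entries of law $\theta\operatorname{Law}(\xi)+(1-\theta)\operatorname{Law}(\xi^0)$ elsewhere. For any position $e=(a,b)$, the derivative with respect to $A_e$ is denoted by $\partial_e$ or $\partial_{ab}$.

**Proposition 3.4 (Smoothness in one entry).** Let $\Psi$ be as above. There is $C=C(k,K)$ such that, for all fixed $j,m$ and all large $n$,
$$\big|\partial_{ab}^j\,\mathbf E\Psi(e^{u/n}Z_{\theta,\mathfrak a})\big|\le n^C .$$
The bound is uniform in $a,b,\theta$, in $\mathfrak a\in\mathcal A_m$, in deterministic $|u|\le n$, and in $\mathsf w$ ranging over a bounded subset of $C_c^\infty$.

The essential point is that $C$ does not depend on $j$.

Section 4 deduces the main results from Propositions 3.2 and 3.3. Section 5 derives Proposition 3.3 from Proposition 3.4, which is proved in Section 6. Proposition 3.2 is proved in Appendix A.

## 4. Central limit theorem: Proof of Theorems 2.2 and 2.3

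### 4.1. Reduction to regularised matrices

**Lemma 4.1.** Let $\widehat X:=X+n^{-K}G$.

(i) Condition on the positions and values of the entries with $|x_{ab}|>n^{-\epsilon}$. For a suitable $\tau_n\to0$, outside an event of probability $o(1)$, the conditional law of $\widehat X$ is that of a regularised matrix.

(ii) Given $R$ and $K_1$, for large enough $K$ we have $\operatorname{Tr}f(\widehat X)-\operatorname{Tr}f(X)\to0$ in probability, uniformly in $f$ supported in $\{|z|\le R\}$ with $\|f\|_{C^2}\le n^{K_1}$.

*Proof.* (i) Let $A_0$ consist of the large entries, and let $\xi$ be $\chi$ conditioned on the complement of $\mathcal H:=\{|\chi|>n^{1/2-\epsilon}\}$. The expected number of large entries is $o(n^{4\epsilon})$, so their indices are all distinct with probability $1-o(1)$. Both $\mathbf E\sum_js_j^4$ and $\operatorname{Var}\sum_js_j^2$ are at most $\mathbf E\chi^41_{\mathcal H}=o(1)$. Moreover,
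$$\mathbf E\sum_js_j^2=n\mathbf E\chi^21_{\mathcal H}=n-n\mathbf E\xi^2+o(1),\qquad|\mathbf E\xi|\lesssim n^{-3/2+3\epsilon},\qquad\mathbf E\xi^4\to\mathbf E\chi^4 .$$
Markov's inequality gives the claim.

(ii) By (I2) and Fubini's theorem there is $B$ such that, with probability $1-o(1)$, the set $\{|z|\le R:\|(X-z)^{-1}\|>n^B\}$ has area at most $n^{-2K_1-6}$. We may assume $\|X\|,\|G\|\le n$. Then both log-determinants have $L^2$ norm $O(n\log n)$ on the disk, so this set contributes $o(1)$ to (3.1). Elsewhere the two log-determinants differ by $O(n^{B+2-K})$. ∎

### 4.2. Proof of Theorem 2.3

Take $K\ge K_1+1$ as in Lemma 4.1(ii). By that lemma and Proposition 3.3(i), it suffices to show that $\mathbf E[F_f^2w(Z)]\lesssim1$ for every weight, uniformly in regularised $Z$ and $f\in\mathcal F_n$.

Let $r=n^{-3/4}$ and $g=f_r$. Then $\|f-g\|_{L^2}\lesssim r$ and
$$\|f-g\|^2_{L^2(\mathbf R)}\lesssim\|f-g\|_{L^2}\|\nabla(f-g)\|_{L^2}\lesssim r .$$
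Proposition 3.2 and (3.4) give $\mathbf E[F_{f-g}^2w(Z)]\lesssim n^{1/20-1/4}$.

For $|u|\le1$ put $g^u:=g(e^{u/n}\cdot)-g$. Then
$$F_g(Z)=F_g(e^{u/n}Z)-F_{g^u}(Z)-m_n(g^u).$$
Square this identity, multiply by $w(Z)$, take the expectation and average over $|u|\le1$. We bound the three terms in turn.

By (3.2) there is a weight $w'$ with $w(Z)\le w'(e^{u/n}Z)$. Hence the first term contributes $O(1)$, by (3.3) and Proposition 3.2. Since $\|\nabla g^u\|_{L^2}\lesssim n^{-1}\|g\|_{H^2}\lesssim n^{-1/4}$, the second term contributes $o(1)$ by (3.4). Finally, $m_n(g^u)=\mathbf EF_g(e^{u/n}G)$. The density of $e^{u/n}G$ with respect to $G$ has second moment $(2e^{2u/n}-e^{4u/n})^{-n^2/2}\lesssim1$. Thus $|m_n(g^u)|\lesssim1$ by Cauchy–Schwarz and Proposition 3.2. ∎

### 4.3. Smooth test functions

We prove (2.1) for a fixed $f\in C_c^\infty$ under Assumption 2.1 alone.

Let $X'$ have entries given by a symmetric law on at most three points, with variance one and fourth cumulant $\kappa_4$. Then $Z':=X'+n^{-K}G$ is regularised, with $A_0=0$. By Taylor's formula, the circular law and Lemma 4.1(ii), for both $Y=\widehat X$ and $Y=Z'$,
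$$F_f(e^{u/n}Y)=F_f(Y)+c_fu+o_{\mathbf P}(1),\qquad c_f:=\frac1\pi\int_{\mathbf D}(x\partial_x+y\partial_y)f\,d^2z .\tag{4.1}$$
By (I1), $F_f(e^{u/n}Z')\Rightarrow\mathcal N(\kappa_4b(f),V_f+c_f^2)$.

Let $Z$ be any sequence of regularised matrices, and let $0\le\mathsf w\le1$. Consider the measure
$$\mu_n:=\mathbf E\big[w(e^{u/n}Z);\,F_f(e^{u/n}Z)\in\cdot\,\big]$$
and its analogue $\mu_n'$ for $Z'$. By (I1) all moments of $F_f(G)$ are bounded. By Proposition 3.3(ii) and (iii), the moments of $\mu_n$ and $\mu_n'$ are therefore bounded and asymptotically equal. Every limit point of $\mu'_n$ is dominated by a Gaussian law, so it is determined by its moments. Hence $\mu_n-\mu_n'\to0$ weakly.

Take $\mathsf w=1$ on larger and larger cubes. By Proposition 3.3(i) and (3.2), $F_f(e^{u/n}Z)$ has the same limit as $F_f(e^{u/n}Z')$. By Lemma 4.1(i), so does $F_f(e^{u/n}\widehat X)$. Since $u$ is independent of $\widehat X$, we can divide the characteristic functions in (4.1) by that of $c_fu$. With Lemma 4.1(ii) this gives (2.1).

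### 4.4. Proof of Theorem 2.2

We first claim that, for $r=n^{-K_0}$ with $K_0$ large enough,
$$F_f(X)-F_{f_r}(X)\to0\quad\text{in probability}.\tag{4.2}$$
In case (b) this follows from $\|f-f_r\|_\infty\lesssim r^c$. In case (a), Proposition 3.2 gives $|m_n(f-f_r)|\lesssim nr+\sqrt{nr}$, so it remains to treat $\operatorname{Tr}(f-f_r)(X)$.

Write the law of $\chi$ as $p\mu_1+(1-p)\mu_2$, with $0<p\le1/2$ and $\mu_1$ a Hölder probability measure. Mark the entries drawn from $\mu_1$, and let $M_a$ be the set of columns marked in row $a$. Choose $R$ so that $\operatorname{supp}f\subset\{|z|\le R-2\}$. Let $\mathcal G_a$ be the event that

* $X$ without row $a$ has norm at most $n$, and
* for all $|z|\le R$, the matrix $X-z$ without row $a$ and without the columns $M_a$ has least singular value at least $1/n$.

The event $\mathcal G:=\bigcap_a\mathcal G_a$ has probability $1-o(1)$. Indeed, up to an exponentially small probability, $|M_a|\ge pn/2$. For fixed $z$, Lemma 6.1 below then shows that each remaining column is at distance at least $c$ from the span of the others, again up to an exponentially small probability. The least singular value is thus at least $cn^{-1/2}$, and a net in $z$ finishes the argument.

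On $\mathcal G_a$, a unit null vector of $X-z$ without row $a$ has a coordinate of modulus at least $n^{-3}$ in $M_a$. The event $\mathcal G_a$ depends only on $M_a$ and the other rows. Using the randomness of that one marked entry, the probability that $\mathcal G_a$ holds and row $a$ of $X-z$ is within $\rho$ of the span of the other rows is at most $n^C\rho^c$. An eigenvalue within $\rho$ of $z$ forces one of these $n$ distances to be at most $\sqrt n\rho$. Therefore the measure $\nu_n:=\mathbf E[1_{\mathcal G}\sum_i\delta_{\sigma_i}]$ satisfies
$$\nu_n(B(z,\rho))\le n^C\rho^c\qquad(|z|\le R,\ \rho>0).$$
In particular it does not charge the exceptional set of $f$. By Poincaré's inequality, $|f_\rho-f_{\rho/2}|(z)\lesssim\|\nabla f\|_{L^2(B(z,\rho))}$. Hence $\|f_\rho-f_{\rho/2}\|_{L^2(\nu_n)}\lesssim n^C\rho^{c/2}$. Summing over $\rho=2^{-j}r$ proves (4.2).

Given $\delta>0$, choose $g\in C_c^\infty$ with $\|f-g\|_{H^1}<\delta/2$, supported in a disk independent of $\delta$. For large $n$ the function $(f_r-g)/\delta$ belongs to a class $\mathcal F_n$ whose parameters do not depend on $\delta$. Now
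$$F_f(X)=F_g(X)+\delta F_{(f_r-g)/\delta}(X)+o_{\mathbf P}(1).$$
Apply Section 4.3 to the first term and Theorem 2.3 to the second, and let $\delta\to0$. ∎

### 4.5. Proof of Proposition 2.4

We choose dimensions $n_k$ and functions $h_k\in C_c^\infty(B(0,3))$ inductively. Take $n_k\ge4n_{k-1}^4$ so large that, in dimension $n_k$, $|F_{h_1+\dots+h_{k-1}}(X)|\le n_k^{1/4}$ with probability at least $3/4$. This is possible by Section 4.3.

There is a finite set $E_k\subset B(0,2)$ which contains all eigenvalues in $B(0,2)$ with probability at least $3/4$. Points in the plane have zero capacity. So we can choose $0\le h_k\le n_k^{-1/2}$, with equality on $E_k$, such that $\|h_k\|_{H^1}\le n_k^{-2}$. Then $f:=\sum_kh_k$ is continuous and lies in $H^1$.

In dimension $n_k$, the terms $h_j$ with $j>k$ contribute $O(1)$ to $F_f(X)$, and $m_{n_k}(h_k)=O(1)$ by Proposition 3.2. By the circular law, $F_f(X)\ge\sqrt{n_k}/2$ with probability at least $1/2-o(1)$. ∎

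## 5. Comparison with the Ginibre ensemble: Proof of Proposition 3.3

Let $\Theta$ be a bounded measurable function of a matrix, invariant under orthogonal conjugation. For $\mathfrak a\in\mathcal A_m$ write $Z=Z_{\theta,\mathfrak a}$ and $h(\mathfrak a):=\mathbf E\Theta(Z)$. Since $Z$ has a Schwartz density, $h$ is smooth in $A$, and derivatives of $\Theta$ may be taken in the sense of distributions. For a polynomial $\mathcal D$ in the $\partial_e$ we write $\langle\mathcal D\rangle:=\mathcal Dh(\mathfrak a)$. Errors are measured by
$$\mathfrak e:=\sup\big\{|\partial^\alpha h(\mathfrak a')|:\ 1\le|\alpha|\le12,\ \mathfrak a'\in\mathcal A_{m+4}\big\}.$$

### 5.1. Derivatives are controlled by values

**Lemma 5.1.** Let $\Theta=\Psi(e^{u/n}\cdot)$ with $|u|\le n$, or let $\Theta$ be the average of this function over a centred Gaussian $u$ of bounded variance. Then
$$\mathfrak e\lesssim n^{12\gamma}\sup_{\mathcal A_{m+16}}|h|+n^{-D}.$$

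*Proof.* Differentiating the density of $n^{-K}G$ gives the crude bound $|\partial^\beta h|\le n^{C_\beta}$ for every $\beta$. In particular, the values $|u|>n$ are negligible in the Gaussian average.

Fix $\mathfrak a'$ and $\alpha$. Vary each of the at most twelve entries occurring in $\alpha$ by at most $n^{-\gamma}$. This gives a cube of configurations in $\mathcal A_{m+16}$. On it, interpolate $h$ at equally spaced nodes, one variable after another, by a polynomial $Q$ of degree less than $j$ in each variable. By Proposition 3.4, $|h-Q|\lesssim n^{C-\gamma j}$ on the cube. Also $|\partial^\beta Q|\lesssim n^{\gamma|\beta|}\sup|h|$.

Approximating $\partial^\alpha(h-Q)$ by a finite difference of step $t$ gives
$$|\partial^\alpha(h-Q)(\mathfrak a')|\lesssim t^{-12}n^{C-\gamma j}+tn^{C'},$$
where $C,C'$ do not depend on $j$. Choose $t=n^{-C'-D}$, and then choose $j$ large. ∎

### 5.2. Identities from orthogonal invariance

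For distinct $a,b,c,d\notin S$ set
$$\mathsf A:=\langle\partial_{ab}^2\partial_{cd}^2\rangle,\qquad\mathsf B:=\langle\partial_{ab}\partial_{cb}\partial_{cd}\partial_{ad}\rangle .$$
By permutation symmetry these numbers do not depend on the indices. Let $\kappa:=\mathbf E\xi^4-\mathbf E(\xi^0)^4=\kappa_4+o(1)$.

**Lemma 5.2.** For every bounded invariant $\Theta$,
$$\partial_\theta h=\frac\kappa8\mathsf A+\frac\kappa4\mathsf B+O(n^{-\epsilon}\mathfrak e),\tag{5.1}$$
$$\partial_u\mathbf E\Theta(e^{u/n}Z)\big|_{u=0}=O(\mathfrak e),\qquad\partial_u^2\mathbf E\Theta(e^{u/n}Z)\big|_{u=0}=\mathsf A+O(n^{-\epsilon}\mathfrak e),\tag{5.2}$$
$$\mathbf E\big[(T_2(Z)-\theta\kappa-\mathsf s)\Theta(Z)\big]=\mathsf B+O\big(n^{-\epsilon}\mathfrak e+n^{-\gamma}\mathbf E|\Theta(Z)|+n^{-D}\|\Theta\|_\infty\big).\tag{5.3}$$

*Proof.* Conditioning on an entry $\Xi_e$ adds $e$ to $P$ and changes $A_e$ by at most $n^{-\epsilon}$. It therefore raises the level by one. For $e\notin P$ and a monomial $\mathcal D$ of degree at most nine, the cumulant expansion gives
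$$\mathbf E[Z_e\,\mathcal D\Theta(Z)]=(A_e+c_1)\langle\mathcal D\rangle+c_2\langle\partial_e\mathcal D\rangle+\frac{c_3}2\langle\partial_e^2\mathcal D\rangle+O(n^{-2}\mathfrak e).\tag{5.4}$$
Here $c_1=O(n^{-7/4})$, $c_2=n^{-1}+O(n^{-3/2})$ and $c_3=O(n^{-3/2})$ do not depend on $e$. For $e\in P$ the formula holds with $c_1=c_3=0$ and $c_2=n^{-2K-1}$. For a product of up to four distinct entries we expand one entry after another, stopping after the $c_2$ term. Each remainder is then $O(n^{-3/2})$ times a second derivative at the next level.

*Step 1: rotations.* Let $a\ne c$ lie outside $S$. Let $R_{ac}$ be the generator of rotations of the $(a,c)$ plane, acting on polynomials in the $\partial_e$. On a monomial, it is the sum over all ways of replacing one index $a$ by $c$, minus the same sum with $a$ and $c$ exchanged. The invariance of $\Theta$ gives
$$\sum_i\big(Z_{ci}\partial_{ai}-Z_{ai}\partial_{ci}+Z_{ic}\partial_{ia}-Z_{ia}\partial_{ic}\big)\mathcal D\Theta=(R_{ac}\mathcal D)\Theta .$$
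Take expectations and use (5.4). None of these entries lies in $S\times S$, and the $c_2$ terms cancel. For $\deg\mathcal D\le7$ we obtain
$$|\langle R_{ac}\mathcal D\rangle|\lesssim n^{-3/4}\mathfrak e+n^{-3/2}\sum_i\sum_{\mathcal D_i}|\langle\mathcal D_i\mathcal D\rangle|,\tag{5.5}$$
where $\mathcal D_i$ runs over $\partial_{ai}^2\partial_{ci}$, $\partial_{ai}\partial_{ci}^2$, $\partial_{ia}^2\partial_{ic}$ and $\partial_{ia}\partial_{ic}^2$. In particular $\langle R_{ac}\mathcal D\rangle=O(n^{-1/2}\mathfrak e)$.

Call a monomial *odd* if some index $a\notin S$ occurs in it an odd number of times. Take $c\notin S$ not occurring in it. Rotation by $\pi$ in the $(a,c)$ plane changes the sign of the monomial. Integrating the last bound along this rotation shows that $\langle\mathcal D\rangle=O(n^{-1/2}\mathfrak e)$ for odd $\mathcal D$ of degree at most seven.

Now let $\deg\mathcal D\le4$. In (5.5) the monomial $\mathcal D_i\mathcal D$ is odd for all but $|S|+O(1)$ values of $i$. Inserting the bound just proved, and then rotating once more, we get
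$$\langle R_{ac}\mathcal D\rangle=O(n^{-3/4}\mathfrak e),\qquad\langle\mathcal D\rangle=O(n^{-3/4}\mathfrak e)\ \text{ if $\mathcal D$ is odd}.\tag{5.6}$$
We apply this to
$$R_{ac}(\partial_{ab}^3\partial_{cb})=3\partial_{ab}^2\partial_{cb}^2-\partial_{ab}^4,$$
$$R_{bd}(\partial_{ab}^2\partial_{cb}\partial_{cd})=2\partial_{ab}\partial_{cb}\partial_{cd}\partial_{ad}+\partial_{ab}^2\partial_{cd}^2-\partial_{ab}^2\partial_{cb}^2 ,$$
and conclude that
$$\langle\partial_{ab}^4\rangle=3\mathsf A+6\mathsf B+O(n^{-3/4}\mathfrak e).\tag{5.7}$$

*Step 2: proof of (5.1).* Differentiate the product measure in $\theta$ and Taylor expand in the entry concerned to fourth order. The second moments agree, and the remainder is $O(n^{-2-\epsilon}\mathfrak e)$. A derivative taken at $\Xi_e=0$ differs from its average over $\Xi_e$ by $O(\mathfrak e/n)$. Thus
$$\partial_\theta h=\sum_{e\notin P}\Big(\frac{\mathbf E\xi}{n^{1/2}}\langle\partial_e\rangle+\frac{\mathbf E\xi^3}{6n^{3/2}}\langle\partial_e^3\rangle+\frac{\kappa}{24n^2}\langle\partial_e^4\rangle\Big)+O(n^{-\epsilon}\mathfrak e).$$
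The $O(n(|S|+1))$ positions that are diagonal or have an index in $S$ are negligible. For the others we use (5.6) and (5.7).

*Step 3: proof of (5.2).* The two derivatives in $u$ act on $\Theta$ as
$$n^{-1}\sum_eZ_e\partial_e\qquad\text{and}\qquad n^{-2}\sum_{e,e'}Z_eZ_{e'}\partial_e\partial_{e'}+n^{-2}\sum_eZ_e\partial_e .$$
Since $\|A\|_1\lesssim n^{4\epsilon}$, the first has expectation $O(\mathfrak e)$ by (5.4). In the second, the terms with $e=e'$ contribute $O(\mathfrak e/n)$, as does the single sum. The remaining terms give $n^{-4}\sum_{e\neq e'}\langle\partial_e^2\partial_{e'}^2\rangle+O(n^{-1/2}\mathfrak e)=\mathsf A+O(n^{-1/2}\mathfrak e)$.

*Step 4: proof of (5.3).* Let
$$Q(Z):=\sum_{a\ne c,\ b\ne d}Z_{ab}Z_{cb}Z_{cd}Z_{ad},$$
and expand the four distinct entries in $\mathbf E[Q\Theta]$. The quadruples of distinct indices outside $S$ give $\mathsf B+O(n^{-1/2}(\mathfrak e+|h|))$. For the other quadruples, each entry produces either $A_e$ or a coefficient $O(1/n)$. All resulting terms except $Q(A)h$ add up to $O(n^{12\epsilon-1}(\mathfrak e+|h|))$. Two adjacent factors of $Q(A)$ cannot both come from $A_0$, and two opposite factors determine the quadruple. Hence $|Q(A)|\lesssim\|A-A_0\|_1^2\lesssim n^{-\gamma}$.

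It remains to show that, with very high probability,
$$Q(Z)=T_2(Z)-\theta\kappa-\mathsf s+O(n^{-\gamma}).\tag{5.8}$$
Put $r_a:=\sum_bZ_{ab}^2-1$ and $\tilde r_b:=\sum_aZ_{ab}^2-1$. By inclusion–exclusion,
$$Q(Z)=\operatorname{Tr}(ZZ^t)^2-4\|Z\|_2^2+2n-\sum_ar_a^2-\sum_b\tilde r_b^2+\sum_eZ_e^4 .$$
We have $\|Z\|\le5$ by (I3), and $\mathbf E\operatorname{Tr}(GG^t)^2=2n+1$. So the first three terms equal $T_2+1$, up to an exponentially small error.

Let $W:=Z-A$ and $r_a^0:=\sum_bW_{ab}^2-1$. Bernstein's inequality gives $|r_a^0|\le n^{-\epsilon}$ and $\sum_e|A_eW_e|\le n^{-\epsilon/2}$. Therefore
$$\sum_a\Big|r_a-r_a^0-\sum_b(A_0)_{ab}^2\Big|\lesssim n^{-\gamma}.$$
The variables $(r_a^0)^2$ are independent, with mean $(2+\theta\kappa)/n+O(n^{-3/2})$. After truncating them at $n^{-2\epsilon}$, Bernstein's inequality gives $\sum_a(r_a^0)^2=2+\theta\kappa+O(n^{-\epsilon/2})$ and $\sum_{a\in S}(r_a^0)^2\le n^{-\epsilon}$. Hence $\sum_ar_a^2=2+\theta\kappa+\mathsf s+O(n^{-\gamma})$, and the same holds for $\tilde r$. In the same way, $\sum_eZ_e^4=3+\theta\kappa+\mathsf s+O(n^{-\gamma})$. This proves (5.8). ∎

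### 5.3. Large entries in a Gaussian matrix

**Lemma 5.3.** Let $\theta=0$ and $\mathfrak a\in\mathcal A_m$. There is a function $\mathcal L$ with $0\le\mathcal L\lesssim e^{T_3}$ and $\mathbf E(\mathcal L(G)-1)^2=o(1)$ such that, for every bounded invariant $\Theta$,
$$h(\mathfrak a)=\mathbf E[\mathcal L(G)\Theta(G)]+O\big(n^{-\epsilon}\mathfrak e+n^{-D}\|\Theta\|_\infty\big).$$

*Proof.* Removing the elements of $P$ one at a time costs $O(|P|\mathfrak e/n)$. Afterwards $Z$ has the law of $\varsigma G+A$, up to total variation $n^{-D}$.

View $A$ as an $|S|\times|S|$ matrix, and put $B:=A/\varsigma^2$ and $\Gamma:=1+BB^t+B^tB$. Let $U$ be an independent $n\times|S|$ matrix with density proportional to
$$\exp\Big(\frac n{2\varsigma^2}\|UAU^t\|_2^2-\frac n2\operatorname{Tr}U\Gamma U^t\Big)\,1\big(\|U^tU-1\|\le n^{-1/3}\big).$$
The matrix $UAU^t$ is orthogonally conjugate to $A':=(U^tU)^{1/2}A(U^tU)^{1/2}$, and $\|A'-A\|_1\lesssim|S|^2n^{-1/3}$. By invariance, replacing $\varsigma G+A$ by $\varsigma G+UAU^t$ therefore costs an admissible error.

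Integrating out $U$, we find that on $\{\|Y\|\le10\}$ the latter matrix has, with respect to $G$, a density proportional to
$$\exp\Big(\frac n2(1-\varsigma^{-2})\|Y\|_2^2+\frac12\log\det\mathcal R_A(Y)\Big)\Pi(Y),\qquad\mathcal R_A(Y):=(\Gamma\otimes1-B\otimes Y-B^t\otimes Y^t)^{-1}.$$
Here $\Pi(Y)$ is the probability that $\|U^tU-1\|\le n^{-1/3}$ when $U$ is centred Gaussian with covariance $\mathcal R_A(Y)/n$. For $A=A_0$ the exponent equals $T_3$ plus a constant, by the definition of $g_3$. So the density is $c_ne^{T_3+V}\Pi$, where $V$ equals $\frac12\log\det\mathcal R_A-\frac12\log\det\mathcal R_{A_0}$ plus a constant of our choice.

*The term $V$ is small.* Along the segment from $A_0$ to $A$, the rows and columns of $B$ have $\ell^1$ norm $o(1)$. By the Neumann series, each $n\times n$ block $\mathcal R_{ij}$ is bounded in operator norm and is $O(1)$-Lipschitz in $Y$ for $\|\cdot\|_2$. The derivative of $\log\det\mathcal R_A$ in one entry of $B$ is a linear combination of terms $\operatorname{Tr}\mathcal R_{ij}$ and $\operatorname{Tr}\mathcal R_{ij}Y$, whose coefficients have bounded absolute sum. Hence $V$ is $O(n^{1/2-\gamma})$-Lipschitz.

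Extend $V$ to all $Y$ with the same Lipschitz constant, and normalise it by $\mathbf EV(G)=0$. By Gaussian concentration and (3.2), $V(G)$ and $T_3(G)$ are subgaussian with parameters $O(n^{-\gamma})$ and $O(\tau)$.

*The factor $\Pi(G)$ tends to one.* Let $M_{ij}:=n^{-1}\operatorname{Tr}\mathcal R_{ij}(G)$. We insert a Lipschitz cutoff in $\|G\|$ between $9$ and $10$, which causes exponentially small errors. By the Poincaré inequality, $\operatorname{Var}M_{ij}\lesssim1/n$. Take the normalised partial trace of $\mathcal R_A^{-1}\mathcal R_A=1$ and integrate by parts in $G$. For $\bar M:=\mathbf EM$ this gives
$$(\Gamma-B\bar MB^t-B^t\bar MB)\bar M=1+O(|S|^2n^{-1/2}).$$
With $\Delta:=\bar M-1$, this reads $\Delta=(B\Delta B^t+B^t\Delta B)\bar M+O(|S|^2n^{-1/2})$. Since $\|B\|=o(1)$ and $\|\bar M\|\le2$, we get $\|\Delta\|\lesssim|S|^2n^{-1/2}$. Given $G$, the Gaussian Gram matrix $U^tU$ has mean $M$ and entries of variance $O(1/n)$. Thus $\Pi(G)\to1$ in probability.

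It follows that $e^{T_3+V}\Pi\,1(\|G\|\le10)\to1$ in $L^2$. As $\|\varsigma G+UAU^t\|\le10$ with very high probability, $c_n\to1$. Set
$$\mathcal L:=c_ne^{T_3+V}\Pi\,1(\|Y\|\le10,\ V\le1).$$
By Cauchy–Schwarz, the mass discarded on $\{V>1\}$ is $O(n^{-D})$. ∎

### 5.4. Closing the estimates

*Proof of (i).* For $\Theta=T_i$ we have $\mathfrak e\lesssim1$ by (3.2). The Efron–Stein inequality and (3.2) give
$$\operatorname{Var}T_i(Z)\lesssim n^{-1}\mathbf E\|\nabla T_i(Z)\|_2^2+\sum_e\mathbf E(Z_e-A_e)^4\lesssim1,$$
and the same bound holds for $G$. By (5.1) and Lemma 5.3, $\mathbf ET_i(Z)=\mathbf E[\mathcal L(G)T_i(G)]+O(1)=O(1)$.

*The compensated interpolation.* Let $u_\theta\sim\mathcal N(0,1+(1-\theta)\kappa/4)$. The variance is positive because $\kappa_4\ge-2$. Define
$$\Psi_\theta:=\Psi\exp\Big(\frac\kappa4\int_\theta^1(T_2-\vartheta\kappa-\mathsf s)\,d\vartheta\Big),\qquad\varphi(\theta,\mathfrak a):=\mathbf E\Psi_\theta(e^{u_\theta/n}Z_{\theta,\mathfrak a}),$$
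$$H_m:=\sup_{\theta\in[0,1],\ \mathfrak a\in\mathcal A_m}\mathbf E\big|\Psi_\theta(e^{u_\theta/n}Z_{\theta,\mathfrak a})\big| .$$
Each $\Psi_\theta$ is $F_f^k$ times a weight from a bounded family. We apply the preceding lemmas to $\Theta=\mathbf E_{u_\theta}\Psi_\theta(e^{u_\theta/n}\cdot)$. Up to the errors in Lemma 5.2, the derivative $\partial_\theta\varphi$ has three parts.

* The law of the entries contributes $\frac\kappa8\mathsf A+\frac\kappa4\mathsf B$, by (5.1).
* The variance of $u_\theta$ contributes $-\frac\kappa8\mathsf A$, by (5.2) and the heat equation.
* The exponential contributes $-\frac\kappa4\mathsf B$, by (5.3).

In the third part we replaced $T_2(e^{u/n}Z)$ by $T_2(Z)$. To justify this, we may assume $|u|\le n^\epsilon$ and $\|Z\|\le5$. If $w(Y)\neq0$ for $Y=e^{u/n}Z$, then $\|Y\|_2^2=n+O(1)$ and $\operatorname{Tr}(YY^t)^2=2n+O(1)$. The terms of $T_2(e^{-u/n}Y)$ linear in $u$ then cancel to leading order, and the difference is $O(n^{-1/2})$.

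The three parts add up to zero. With Lemmas 5.1 and 5.3 we obtain, for $\mathfrak a\in\mathcal A_m$,
$$\varphi(\theta,\mathfrak a)=\mathbf E\big[\mathcal L(G)\Psi_0(e^{u_0/n}G)\big]+O\big(n^{-\gamma}H_{m+16}+n^{-D}\big).\tag{5.9}$$

*Proof of (ii).* Now $\Psi\ge0$. In the main term of (5.9) we may assume $|u_0|\le n^\epsilon$ and $\|G\|\le5$. Where $w(e^{u/n}G)\ne0$, we have $\mathcal L(G)\lesssim e^{T_3(G)}\lesssim e^{C|u|}$ by (3.2). The density of $e^{u/n}G$ with respect to $G$ at $Y$ is
$$\exp\Big(-nu+\frac n2(1-e^{-2u/n})\|Y\|_2^2\Big)\le\exp\big(u(\|Y\|_2^2-n)\big),$$
which is at most $e^{C|u|}$ if $w(Y)\neq0$ and $\|Y\|\le10$. Hence
$$H_m\lesssim\mathbf EF_f(G)^k+n^{-\gamma}H_{m+16}+n^{-D}.$$
Trivially $H_m\le n^C$ with $C$ independent of $m$. A bounded number of iterations gives
$$H_m\lesssim\mathbf EF_f(G)^k+n^{-D},\tag{5.10}$$
which contains (3.3).

For (3.4), let $H'_m$ be the supremum of $\mathbf E\Psi(e^{u/n}Z_{1,\mathfrak a})$ over deterministic $|u|\le m$ and $\mathfrak a\in\mathcal A_m$. Compare the value at $u$ with its average over $[u,u+n^{-1/20}]$. By the first bound in (5.2) and Lemma 5.1,
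$$H_m'\lesssim n^{1/20}H_m+n^{12\gamma-1/20}H'_{m+16}+n^{-D}.$$
Iterating and using (5.10) proves (3.4).

*Proof of (iii).* Since $|F_f|^k\le1+F_f^{2k}$, the bound (5.10) for the exponents $0$ and $2k$ shows that $H_{16}\lesssim1$. Use (5.9) with $\theta=1$ and $m=0$. On its right side, $F_f^kw(e^{u/n}G)$ is bounded in $L^2$ by $Ce^{C|u|}$ for $|u|\le n^\epsilon$, by the density estimate above. We may therefore substitute $\mathcal L\to1$, $\kappa\to\kappa_4$, $\mathsf s\to0$ and $T_3\to0$ at a cost $o(1)$. ∎

## 6. Smoothness in one entry: Proof of Proposition 3.4

The idea is that finitely many determinants depend on row $a$ only through finitely many linear forms. We show that these forms have a smooth joint density, and that a change of the entry $(a,b)$ can be absorbed by a mild affine change of variables.

By (3.1) and (3.2), it suffices to bound the derivatives of $\mathbf E\Theta(Z+sE_{ab})$ at $s=0$, where $Z=Z_{\theta,\mathfrak a}=A+W$ and
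$$\Theta(Y):=w(e^{u/n}Y)\prod_{i=1}^k\log|\det(z_i-Y)|,\qquad k\ge1 .$$
The $z_i$ are bounded. We may assume that the $d:=2k$ points $z_i,\bar z_i$ are distinct, but no constant may depend on their separation. Raising $m$ by one, we assume $a,b\in S$. Each row and each column contains at most $m+1$ positions of $P$.

Let $p(\zeta):=\prod_i(\zeta-z_i)(\zeta-\bar z_i)$ and $\mathscr R:=\mathbf R[\zeta]/(p)$. We represent $q\in\mathscr R$ by a polynomial of degree less than $d$. Let $|q|$ be the Euclidean norm of its coefficients, and let $\ell(q)$ be its coefficient of $\zeta^{d-1}$. Then $|qq'|\lesssim|q||q'|$. The matrix $(\ell(\zeta^{i+j}))_{i,j<d}$ is anti-triangular with unit antidiagonal, so
$$|q|\sim\max_{i<d}|\ell(\zeta^iq)|.\tag{6.1}$$
By Lagrange interpolation,
$$r_q(Y):=\ell\big(q(\zeta-Y)^{-1}\big)=\sum_{p(z)=0}\frac{q(z)}{p'(z)}(z-Y)^{-1}=-q(Y)p(Y)^{-1}.\tag{6.2}$$
Almost surely $p(Y)$ is invertible for every principal submatrix $Y$ of $Z$.

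For $\mathbf u\in\mathscr R^n$, let $\|\mathbf u\|$ and $\|\mathbf u\|_\infty$ be the $\ell^2$ and $\ell^\infty$ norms of $(|u_c|)_c$, and apply $\ell$ entrywise. For a set of indices $J$ define
$$\mathcal M_J:=\{\mathbf u\in\mathscr R^n:((\zeta-Z)\mathbf u)_c=0\text{ for all }c\notin J\}.$$
This space has real dimension $d|J|$, increases with $J$, and does not depend on the rows in $J$. With $Y:=Z_{J^cJ^c}$ and $\mathbf y_j:=Z_{J^c,j}$, every $\mathbf u\in\mathcal M_J$ satisfies
$$\ell(\mathbf u)_{J^c}=\sum_{j\in J}r_{u_j}(Y)\mathbf y_j .\tag{6.3}$$
Fix $0<\delta<\epsilon/(d+2)$, and put $\lambda:=n^\delta$ and $\nu:=n^{\delta^2/100}$. Exponents in factors $\lambda^C$ depend only on $d$.

### 6.1. Preliminary bounds

Write $\|M\|_{(l)}:=\min\{\|M-M'\|_2:\operatorname{rank}M'\le l\}$.

**Lemma 6.1.** Let $\mathbf x$ have real i.i.d. coordinates with variance $\sim1$ and fourth moment $\lesssim1$. For every real matrix $M$ and vector $\mathbf y$,
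$$\mathbf P\big(\|M\mathbf x+\mathbf y\|<c\|M\|_{(l)}\big)\lesssim e^{-cl}.$$
In particular, the distance from $\mathbf x$ to a complex affine subspace of codimension $l$ is at least $c\sqrt l$, except with probability $O(e^{-cl})$.

*Proof.* Multiplying by a contraction, we lower the $l$ largest singular values of $M$ to the next one. After scaling, $\|M\|=1$ and $\|M\|_2^2\ge l$. The square of the probability is at most $\mathbf P(\|M(\mathbf x-\mathbf x')\|<2c\|M\|_2)$, where $\mathbf x'$ is an independent copy. By the Paley–Zygmund and Markov inequalities,
$$\mathbf P(c_0\le|x_1-x_1'|\le C_0)\ge c_0\tag{6.4}$$
for suitable constants. Let $I$ be the set of coordinates where this event occurs. By Chernoff's bound, the columns in $I$ carry a fixed fraction of $\|M\|_2^2$, except with probability $e^{-cl}$.

Condition on everything except the signs of $x_i-x_i'$ for $i\in I$. The norm is a convex, $C_0$-Lipschitz function of these signs, and its second moment is $\gtrsim\|M\|_2^2$. Talagrand's inequality gives the claim. For the last statement, stack the real and imaginary parts of the orthogonal projection. ∎

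We will apply the lemma to rows and columns of $\sqrt nW$. Conditioning on the positions in $P$ deletes at most $m+1$ columns of $M$ per row or column used.

By (I3), $\|Z\|\le5$ with very high probability. We also use the identity $\sum_is_i(M)^{-2}=\sum_i\operatorname{dist}_i^{-2}$, where $s_i(M)$ are the singular values and $\operatorname{dist}_i$ is the distance from row $i$ to the span of the other rows. The Gaussian component gives $\mathbf P(\operatorname{dist}_i\le t)\le n^Ct$ for the rows of $Y-z$. So every principal submatrix $Y$ satisfies
$$\mathbf P\big(\|(Y-z)^{-1}\|>t\big)\le n^C/t .\tag{6.5}$$

Moreover, with very high probability,
$$q(Z)\text{ has at least }3n/4\text{ singular values}\ge c|q|,\quad\text{for all real $q$ with }\deg q<d.\tag{6.6}$$
To see this, fix $|z|\le10$ and delete $\lceil n/(16d)\rceil$ rows of $Z-z$. By Lemma 6.1 all distances in the remaining matrix are $\gtrsim1$, so $\sum s_i^{-2}\lesssim n$ for that matrix. Hence $Z-z$ has at most $n/(4d)$ singular values below a small constant. A finite net extends this to all $|z|\le10$. For $|z|>10$ all singular values exceed $|z|/2$. Factorising $q$ gives (6.6).

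### 6.2. Delocalisation

**Lemma 6.2.** With very high probability, for all $1\le|J|\le\sqrt n$, all $\mathbf u\in\mathcal M_J$ and all indices $c$,

(a) $\|\mathbf u\|\lesssim\|\ell(\mathbf u)_{J^c}\|$;

(b) $|(W\mathbf u)_c|\le\nu|J|\big(n^{-1/2}\|\mathbf u\|+n^{-\epsilon}\|\mathbf u\|_\infty\big)$;

(c) $\|r_{u_c}(Z)\|_{(\nu^2|J|)}\lesssim\sqrt n\,\|\mathbf u\|$.

*Proof.* (a) By (6.2) and (6.3), $p(Y)\ell(\mathbf u)_{J^c}=-\sum_ju_j(Y)\mathbf y_j$. Condition on $Y$. The matrices $q(Y)\oplus0$ and $q(Z)$ differ by rank $O(|J|)$. By (6.6) we may therefore assume that $\|Y\|\le5$ and $\|q(Y)\|_2^2\gtrsim n|q|^2$ for all $q$.

For a fixed unit vector $\mathbf u_J$, the block row $M=(u_j(Y))_{j\in J}$ then has $\|M\|\lesssim1$ and $\|M\|_2^2\gtrsim n$. Lemma 6.1 gives $\|\sum_ju_j(Y)\mathbf y_j\|\gtrsim1$, except with probability $O(e^{-cn})$. When $\|Z\|\le5$, this expression is $O(1)$-Lipschitz in $\mathbf u_J$. A net of size $e^{C|J|}$ and a union bound over $J$ yield $\|\mathbf u_J\|\lesssim\|\ell(\mathbf u)_{J^c}\|$. The recursion
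$$\ell(\zeta^{i+1}\mathbf u)_{J^c}=Y\ell(\zeta^i\mathbf u)_{J^c}+\sum_{j\in J}\ell(\zeta^iu_j)\mathbf y_j$$
and (6.1) complete the proof of (a).

(b) The space $\mathcal M_{J\cup\{c\}}$ is independent of row $c$. Equip it with the norm $n^{-1/2}\|\cdot\|+n^{-\epsilon}\|\cdot\|_\infty$. For a unit vector, Bernstein's inequality gives $\mathbf P(|(W\mathbf u)_c|>t)\lesssim e^{-c't}$. Take a $1/2$-net of size $e^{C|J|}$ and a union bound over $J$ and $c$.

(c) We may add $c$ to $J$. Let $\Pi$ project onto the orthogonal complement of all vectors $r_q(Y)\mathbf y_j$ with $j\in J\setminus\{c\}$ and $q\in\mathscr R$. It has corank $O(|J|)$ and is independent of $\mathbf y_c$. By (6.3), $\|\mathbf u\|\ge\|\Pi r_{u_c}(Y)\mathbf y_c\|$.

By (6.5), except with probability $n^Ce^{-\nu|J|}$, we have $\|r_q(Y)\|\le e^{C\nu|J|}|q|$ for all $q$. Apply Lemma 6.1 with $l=\nu^2|J|/10$ on a net of $\{|q|=1\}$ with mesh $e^{-C\nu|J|}$. Except with probability $e^{-c'\nu^2|J|}$, we obtain for all $q$
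$$n^{-1/2}\|\Pi r_q(Y)\|_{(l+m+1)}\lesssim\|\Pi r_q(Y)\mathbf y_c\|+|q| .$$
By (6.2) and the Schur complement formula, $r_q(Z)$ and $\Pi r_q(Y)\oplus0$ differ by rank $O(|J|)$. Take $q=u_c$ and a union bound over $J$ and $c$. ∎

**Lemma 6.3.** With very high probability, every $\mathbf u\in\mathcal M_{\{a\}}$ satisfies
$$\|\mathbf u\|_\infty\le\lambda^C\big(n^{-1/2}\|\mathbf u\|+|((\zeta-Z)\mathbf u)_a|\big).$$

*Proof.* Choose $\rho\sim1/\lambda$ such that no root of $p$ has modulus in $(\rho,2\rho)$. Factor $p=p_0p_1$ according to the small and the large roots. The resultant of $p_0$ and $p_1$ is at least $\lambda^{-C}$ in modulus. So the isomorphism $\mathscr R\cong\mathbf R[\zeta]/(p_0)\oplus\mathbf R[\zeta]/(p_1)$ and its inverse have norm at most $\lambda^C$. Lemma 6.2 holds for each factor, and we may treat the two separately.

*All roots have modulus at least $2\rho$.* Then $|\zeta^{-1}|\le\lambda^C$. Since $A_0^2=0$, the matrix $(\zeta-A_0)^{-1}=\zeta^{-1}+\zeta^{-2}A_0$ has norm at most $\lambda^C$ on $\ell^\infty$. Write
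$$\mathbf u=(\zeta-A_0)^{-1}\big[(A-A_0)\mathbf u+W\mathbf u+(\zeta-Z)\mathbf u\big]$$
and use Lemma 6.2(b). For small $\delta$, the resulting term $\lambda^C(n^{-\gamma}+n^{-\epsilon})\|\mathbf u\|_\infty$ is absorbed into the left side.

*All roots have modulus at most $\rho$.* Newton's interpolation formula gives $|\zeta^i|\lesssim(1+i)^d\rho^{i-d}$. Hence the norm $|q|_*:=\sup_{i\ge0}(2\rho)^{-i}|\zeta^iq|$ satisfies
$$|q|\le|q|_*\lesssim\lambda^d|q|,\qquad|\zeta q|_*\le2\rho|q|_* .$$
For $0\le i\le I:=\lceil2/\delta\rceil$ put $L_i:=\nu^{3i}\le\lambda^{1/10}$. Let $\mu_i$ be the maximum of $|u_c|_*$ over all $c$ and all unit vectors $\mathbf u\in\mathcal M_J$ with $|J|\le L_i$.

Let $i<I$, take such a vector, and put $q=u_c$. By Lemma 6.2(c), $r_q(Z)=M+M'$ with $\|M\|_2^2\lesssim n$ and $\operatorname{rank}M'\le\nu^2L_i$. At least half of the columns of $M$ have norm $O(1)$. Choose a set $J'$ of $\operatorname{rank}M'+1\le L_{i+1}$ such columns outside $S$. There is a real vector $\mathbf t$ supported in $J'$ with $M'\mathbf t=0$ and $\|\mathbf t\|_\infty=t_j=1$ for some $j$.

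The vector $\mathbf u':=q(\zeta-Z)^{-1}\mathbf t$ belongs to $\mathcal M_{J'}$, and $\ell(\mathbf u')=M\mathbf t$. By Lemma 6.2(a), $\|\mathbf u'\|\lesssim L_{i+1}$. Since $j\notin S$, row $j$ of the equation $(\zeta-Z)\mathbf u'=q\mathbf t$ reads
$$q=\zeta u_j'-(W\mathbf u')_j .$$
Lemma 6.2(b) now gives
$$\mu_i\lesssim L_{i+1}\Big[\rho\mu_{i+1}+\lambda^d\nu L_{i+1}\big(n^{-1/2}+n^{-\epsilon}\mu_{i+1}\big)\Big].$$
Thus $\mu_i\le\lambda^{-1/2}\mu_{i+1}+\lambda^{d+1}n^{-1/2}$. Since $\mu_I\lesssim\lambda^d$, iteration gives $\mu_0\lesssim\lambda^{d+1}n^{-1/2}$. ∎

### 6.3. Absence of arithmetic structure

Let $\mathcal V:=\ell(\mathcal M_{\{a\}})\subset\mathbf R^n$. On the event of Lemma 6.2(a) it has dimension $d$. Put
$$\psi(\mathbf t):=\sum_{c\notin S}\operatorname{dist}(t_c,\mathbf Z)^2 .$$
Let $\phi$ be the characteristic function of $\sqrt nW_e$ for $e\notin P$. Using $1-|\phi(t)|^2=\mathbf E[1-\cos t(x-x')]$ and (6.4), we find
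$$\sum_{c\notin S}\big(1-|\phi(t_c)|^2\big)\gtrsim\inf_{c_0\le2\pi s\le C_0}\psi(s\mathbf t).\tag{6.7}$$
The left side controls the product of the $|\phi(t_c)|$, because $|\phi|\le e^{-(1-|\phi|^2)/2}$.

**Lemma 6.4.** With very high probability,
$$\psi(\mathbf t)\ge c\min\{\|\mathbf t\|^2,\lambda^2\}\tag{6.8}$$
for all $\mathbf t\in\mathcal V$ with $\|\mathbf t\|\le n^{K+2}$.

*Proof.* If $\|\mathbf t\|\le n^{1/5}$, apply Lemma 6.2(a) with $J=S\cup\{c:|t_c|>1/2\}$. This gives $\psi(\mathbf t)\ge\|\mathbf t_{J^c}\|^2\gtrsim\|\mathbf t\|^2$.

Fix a dyadic $L\in[n^{1/5},n^{K+2}]$. It remains to exclude that the shortest $\mathbf t\in\mathcal V$ with $\|\mathbf t\|\ge n^{1/5}$ and $\psi(\mathbf t)\le\lambda^2$ has length in $[L,2L]$. Let $\mathcal F$ be the deterministic set of orthonormal $n\times d$ frames with the following two properties:

* their span satisfies (6.8) for $\|\mathbf t\|<L$;
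* some multiple $\mathbf t$ of the first column, of length in $[L,2L]$, has $\psi(\mathbf t)\le\lambda^2$.

In the situation to be excluded, $\mathcal V$ has a frame $V\in\mathcal F$. Off row $a$ we have $Z\ell(\mathbf u)=\ell(\zeta\mathbf u)$. By Lemma 6.2(a), it follows that $ZV=V\Lambda$ off row $a$, for a real $d\times d$ matrix $\Lambda$ with $\|\Lambda\|\lesssim1$.

Put $\beta:=\lambda/L$. Outside $S$, the vector $\mathbf t$ is within distance $\lambda$ of an integer point of norm at most $3L$. There are at most $[C(1+L/\sqrt n)]^n$ such points. Hence the pairs $(V,\Lambda)$ admit a $C\beta$-net, with frames in $\mathcal F$, of cardinality at most
$$n^{C|S|}\,[C(1+L/\sqrt n)]^n\,\beta^{-(d-1)n}.$$
If $\|Z\|\le5$, some point $(V_0,\Lambda_0)$ of this net satisfies $\sum_{c\notin S}\|(WV_0-V_0\Lambda_0)_c\|^2\lesssim\beta^2$, where the subscript denotes a row. These rows are independent. By Fourier inversion, (6.7) and the definition of $\mathcal F$,
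$$\mathbf E\exp\Big(-\frac{n\|(WV_0-V_0\Lambda_0)_c\|^2}{\beta^2}\Big)\lesssim\beta^d\int_{\mathbf R^d}e^{-\beta^2\|\mathbf s\|^2/4}\prod_{i\notin S}|\phi((V_0\mathbf s)_i)|\,d\mathbf s\lesssim\beta^d .$$
Here we used (6.8) for $\|\mathbf s\|\le cL$, and the Gaussian factor for larger $\mathbf s$. By Markov's inequality, each net point has probability at most $e^{Cn}\beta^{d(n-|S|)}$. The union bound is at most $n^{C|S|}(C\lambda n^{-1/5})^n$, which is negligible. ∎

### 6.4. Absorbing the perturbation

Let $\mathbf v\in\mathcal M_{\{a\}}$ be the vector with $v_a=1$, so that $\mathcal M_{\{a\}}=\mathscr R\mathbf v$. Put
$$\omega:=\zeta-(A\mathbf v)_a,\qquad\eta:=(W\mathbf v)_a .$$
Let $Y$ be $Z$ without row and column $a$. The Schur complement formula gives, in $\mathscr R$,
$$\det(\zeta-Z-sE_{ab})=\det(\zeta-Y)\,(\omega-\eta-sv_b).\tag{6.9}$$
On the right side only $\eta$ depends on row $a$ of $W$.

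Condition on the other rows. Call them *regular* if Lemma 6.2(a) holds for $J=\{a\}$, the conclusion of Lemma 6.4 holds, and
$$|\log|\det(z_i-Y)||\le n^3,\qquad\|\mathbf v(z_i)\|\le e^n\qquad\text{for all }i .$$
By those lemmas and (6.5), they are regular with very high probability. Assume this for now. Equip $\mathscr R$ with the Euclidean norm
$$|\alpha|_\vee:=\sqrt n\,\sup_{q\ne0}\frac{|\ell(q\alpha)|}{\|\ell(q\mathbf v)\|}.$$
In suitable orthonormal coordinates, $\eta=\sqrt n\,V^t\mathbf x$, where $\mathbf x$ is row $a$ of $W$ and $V$ is an orthonormal frame of $\mathcal V$. We have $|v_c|_\vee\le\sqrt n$ for all $c$. By Lemma 6.2(a),
$$|\beta\alpha|_\vee\lesssim|\beta||\alpha|_\vee\qquad(\alpha,\beta\in\mathscr R).\tag{6.10}$$

*The density of $\eta$.* Write $w_s:=w(e^{u/n}(Z+sE_{ab}))$, and let $\varrho(\cdot,s)$ be the density of $\eta$ under the conditional measure $w_s\,d\mathbf P$. We claim that, for fixed $i$ and $j$,
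$$|\nabla_\eta^i\partial_s^j\varrho|\lesssim\lambda^{d+i}.\tag{6.11}$$
The Fourier transform of $\partial_s^j\varrho$ is $\mathbf E[e^{\mathrm i\sqrt n\,\mathbf t\cdot\mathbf x}\partial_s^jw_s]$ with $\mathbf t\in\mathcal V$. By (3.2), all derivatives of $w_s$ in $s$ and in unit directions of $\mathbf x$ are bounded. So the transform is $O(1)$, which is the bound we use for $\|\mathbf t\|\le\lambda$. For $\|\mathbf t\|\ge n^{K+1}$, integration by parts in the Gaussian component gives $O((n^K/\|\mathbf t\|)^I)$ for every fixed $I$.

For $\lambda\le\|\mathbf t\|\le n^{K+1}$, the left side of (6.7) is $\gtrsim\lambda^2$ by Lemma 6.4. Split $S^c$ into $\lceil\lambda\rceil$ blocks of size $O(n/\lambda)$. One block $B$ contributes $\gtrsim\lambda$ to that sum. Taylor expand $\partial_s^jw_s$ in $\mathbf x_B$ up to degree $2I-1$. By Rosenthal's inequality the remainder contributes $O(\mathbf E\|\mathbf x_B\|^{2I})=O(\lambda^{-I})$. Each of the $O(n^{2I})$ monomials contains fewer than $2I$ coordinates, and its coefficient does not depend on $\mathbf x_B$. Integrating out the other coordinates in $B$ gives a factor $O(e^{-c\lambda})$. Since $I$ is arbitrary, the transform is $O(n^{-D})$ in this range. Fourier inversion proves (6.11).

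*Good points.* Call $\eta_0\in\mathscr R$ *good* if $|\eta_0|_\vee\le n$ and
$$v_b=\alpha+\beta(\omega-\eta_0)\quad\text{for some $\alpha,\beta\in\mathscr R$ with }|\alpha|_\vee+|\beta|\le\lambda^C .\tag{6.12}$$
The actual value $\eta$ is good with very high probability. Indeed, Lemmas 6.3 and 6.2(a), applied to $q\mathbf v$, give
$$|\ell(qv_b)|\le\lambda^C\big(n^{-1/2}\|\ell(q\mathbf v)\|+|q(\omega-\eta)|\big)\qquad\text{for all }q .$$
By the Hahn–Banach theorem, $q\mapsto\ell(qv_b)$ is a sum of two functionals, each bounded by one of these two seminorms. By (6.1), this is (6.12).

Take a smooth partition of unity on $(\mathscr R,|\cdot|_\vee)$, formed by lattice translates of a fixed bump function. Call one of its members $\pi$ good if its support contains a good point $\eta_0$. There are $O(n^{2d})$ good members.

For a good $\pi$, write the conditional expectation of $\pi(\eta)\Theta(Z+sE_{ab})$ as an integral over $\eta$. For $s$ near zero, substitute
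$$\eta=\eta_0-s\alpha+(1-s\beta)\eta' .$$
By (6.12), $\omega-\eta-sv_b=(1-s\beta)(\omega-\eta_0-\eta')$. By (6.9), the integral becomes
$$\int\pi(\eta)\varrho(\eta,s)\prod_{i=1}^k|1-s\beta(z_i)|^2\Big[\log|\det(z_i-Y)|+\log|1-s\beta(z_i)|+\log|(\omega-\eta_0-\eta')(z_i)|\Big]d\eta' .$$
The singular logarithms no longer depend on $s$. At $s=0$ the variable $\eta'$ ranges over a bounded set. The functional $\eta'\mapsto\eta'(z_i)$ has norm between $n^{-1/2}$ and $e^n$, so these logarithms have $L^k$ norm $O(n)$ there. By (6.10)–(6.12), the $j$-th derivative of the integral at $s=0$ is $O(n^{3k}\lambda^{C(j+1)})$.

*The remaining part.* Let $\pi_0$ be the sum of the members that are not good. If the other rows are not regular, let $\pi_0\equiv1$. In $\mathbf E[\pi_0(\eta)\Theta(Z+sE_{ab})]$, absorb $s$ into the Gaussian variable $G_{ab}$. The derivatives in $s$ then fall on its density and on $\pi_0(\eta-sv_b)$, at a cost of $n^{C_j}$. With very high probability, $\pi_0$ and all its derivatives vanish at $\eta$. Also $\mathbf E\Theta(Z)^2\le n^C$ by (6.5). By Hölder's inequality this part contributes $O(n^{-D})$.

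Altogether the $j$-th derivative is $O(n^{2d+3k}\lambda^{C(j+1)})$. Choose $\delta$ so small that $\lambda^{C(j+1)}\le n$. This proves Proposition 3.4. ∎

## Appendix A. The real Ginibre variance: Proof of Proposition 3.2

We work with the eigenvalues of $\sqrt nG$ in the closed upper half-plane. Let $\varpi$ be area measure on the half-plane plus length measure on $\mathbf R$. Write $z=x+\mathrm iy$, $\langle y\rangle:=1+|y|$ and $N:=n-1$. Define
$$E(v):=\sum_{j<N}\frac{v^j}{j!},\qquad\mathsf g(z):=e^{-z^2/2}\operatorname{erfc}(\sqrt2|y|)^{1/2},\qquad\mathsf D(z,z'):=\mathsf g(z)\mathsf g(z')(z-z')E(zz'),$$
$$\mathsf S(z,x'):=\mathsf g(z)\Big[e^{-x'^2/2}E(zx')+\frac{z^N}{(N-1)!}\int_0^{x'}s^{N-1}e^{-s^2/2}ds\Big],$$
$$\mathsf J(x,x'):=\int_{x'}^x\mathsf S(s,x')\,ds-\sqrt{\pi/2}\operatorname{sgn}(x-x').$$
Then $\partial_{x'}\mathsf S=\mathsf D$, and consequently $\mathsf J$ is antisymmetric.

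We use the Pfaffian formulas of [2, 9], in the form valid for both parities of $n$ [20]. With respect to $\varpi$, the one-point density is $|\mathsf D(z,\bar z)|/\sqrt{2\pi}$ off the real axis and $\mathsf S(x,x)/\sqrt{2\pi}$ on it. The truncated two-point function $\rho^T$ satisfies
$$2\pi|\rho^T(z,z')|=\begin{cases}\big||\mathsf D(z,z')|^2-|\mathsf D(z,\bar z')|^2\big|,&z,z'\notin\mathbf R,\\[2pt]2\big|\operatorname{Im}\big(\mathsf D(z,x')\overline{\mathsf S(z,x')}\big)\big|,&z\notin\mathbf R,\ z'=x',\\[2pt]\big|\mathsf S(x,x')\mathsf S(x',x)+\mathsf J(x,x')\mathsf D(x,x')\big|,&z=x,\ z'=x'.\end{cases}\tag{A.1}$$

**Lemma A.1.** Let $\mathsf r:=1+|z-z'|$ and $t:=1+||z|-\sqrt N|+||z'|-\sqrt N|$. Then
$$|\rho^T(z,z')|\lesssim e^{-c\mathsf r^2}+e^{-ct^2}\Big(\frac1{\mathsf r^2}+\frac1{\sqrt N\langle y\rangle\langle y'\rangle}\Big).\tag{A.2}$$
Moreover, the one-point density is bounded.

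*Proof.* Define $e(v)$ by
$$E(v)=e^v1(|v|\le N)+\frac{v^N}{\sqrt N(N-1)!}\,e(v).$$
For $|v|\le N$ we have $e(v)=-N^{-1/2}\sum_{j\ge0}a_j(v/N)^j$ with $a_j=\prod_{i=1}^j(1+i/N)^{-1}$. For $|v|>N$ we have $e(v)=N^{-1/2}\sum_{j\ge0}a_j(N/v)^{j+1}$ with $a_j=\prod_{i=1}^j(1-i/N)$. In both cases $\sum a_j\lesssim\sqrt N$, and the sequence $a_j-a_{j+1}$ is unimodal with maximum $O(N^{-1/2})$. Two summations by parts give
$$|e(v)|\lesssim1,\qquad e(v)=\frac{\sqrt N}{v-N}\Big(1+O\Big(\frac{\sqrt N}{|v-N|}\Big)\Big).\tag{A.3}$$

Put $\phi(z):=\mathsf g(z)z^N(\sqrt N(N-1)!)^{-1/2}$ and $\Phi(x):=\sqrt N\int_0^x\phi(s)s^{-1}ds$. We have $|\mathsf g(z)|^2\lesssim e^{-|z|^2}/\langle y\rangle$. By Stirling's formula,
$$|\phi(z)|^2\lesssim\langle y\rangle^{-1}e^{-(|z|-\sqrt N)^2},$$
and $\Phi$ is real and bounded. Furthermore,
$$\begin{aligned}\mathsf D(z,z')&=(z-z')\Big[\phi(z)\phi(z')e(zz')+O\Big(\frac{e^{-|z-\bar z'|^2/2}}{\sqrt{\langle y\rangle\langle y'\rangle}}\Big)\Big],\\ \mathsf S(z,x')&=\phi(z)\big[\Phi(x')+\phi(x')e(zx')\big]+O\big(e^{-|z-x'|^2/2}\big).\end{aligned}\tag{A.4}$$
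In particular $\mathsf S$, $\mathsf J$ and the one-point density are bounded.

Note that $|z-\bar z'|^2=|z-z'|^2+4yy'\lesssim\mathsf r^2\langle y\rangle\langle y'\rangle$. So the error terms in (A.4) contribute $O(e^{-c\mathsf r^2})$ to (A.1), and we drop them from $\mathsf D$ and $\mathsf S$. What remains is $O(\mathsf r^2e^{-ct^2})$. This proves (A.2) when $\mathsf r\le Ct^2$.

Assume now that $\mathsf r\ge Ct^2$ with $C$ large. Then $t^2\lesssim\sqrt N$, and
$$|z\bar z'-N|=\sqrt N\big(|z-z'|+O(t)\big),\qquad|zz'-N|=\sqrt N\big(|z-\bar z'|+O(t)\big).$$

*Two non-real points.* By (A.3), both $|(z-z')e(zz')|^2$ and $|(z-\bar z')e(z\bar z')|^2$ equal $1+O(yy'/\mathsf r^2+t/\mathsf r)$. The leading terms cancel in (A.1).

*One real point.* Here $(z-x')e(zx')=\operatorname{sgn}x'+O(t/\mathsf r)$ and $e(zx')=O(1/\mathsf r)$. The leading term of $\mathsf D\overline{\mathsf S}$ is therefore real.

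In both cases we are left with the bound $e^{-ct^2}\big(\mathsf r^{-2}+(\mathsf r\langle y\rangle\langle y'\rangle)^{-1}\big)$. For two such points near the upper half-circle, either $\mathsf r\gtrsim\sqrt N$ or $\mathsf r\lesssim y+y'$. This gives (A.2).

*Two real points.* We may take $x=\sqrt N+O(t)$ and $x'=-\sqrt N+O(t)$. For $s\ge0$ we have $e(sx')=O(N^{-1/2})$. Also $\mathsf J(0,x')=-\mathsf J(x',0)$ is exponentially small, because $\mathsf S(s,0)=e^{-s^2/2}$. Since $\int_0^x\phi=\Phi(x)+O(N^{-1/2})$,
$$\mathsf J(x,x')=\mathsf J(0,x')+\int_0^x\mathsf S(s,x')\,ds=\Phi(x)\Phi(x')+O(N^{-1/2}).$$
On the other hand,
$$\mathsf D(x,x')=\phi(x)\phi(x')\big(-1+O(tN^{-1/2})\big),\qquad\mathsf S(x,x')\mathsf S(x',x)=\phi(x)\phi(x')\big(\Phi(x)\Phi(x')+O(N^{-1/2})\big).$$
The leading terms cancel in (A.1), leaving $O(e^{-ct^2}N^{-1/2})$. ∎

*Proof of Proposition 3.2.* The bound on the mean counting measure is part of Lemma A.1. We rescale $f$ by $\sqrt n$, which preserves $\|\nabla f\|_{L^2}$, and replace it by $f_{\rm s}$. Let $\mathsf m=2$ off the real axis and $\mathsf m=1$ on it. Since the total number of eigenvalues is deterministic,
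$$\operatorname{Var}\operatorname{Tr}f=-\frac12\iint(f(z)-f(z'))^2\,\mathsf m(z)\mathsf m(z')\rho^T(z,z')\,d\varpi\,d\varpi .$$
The right side of (A.2) has bounded $\varpi$-integral in either variable. So the variance is $\lesssim\int f^2d\varpi$, which is the second bound in the proposition.

For the first bound, tile the half-plane by unit squares $Q$, and let $f_Q$ be the area averages of $f$. The Poincaré and trace inequalities give $\sum_Q\int_Q|f-f_Q|^2d\varpi\lesssim\|\nabla f\|_{L^2}^2$. Up to a change of $c$, the right side of (A.2) is stable under bounded shifts. By Jensen's inequality we may therefore replace $\varpi$ by area measure. The term $e^{-c\mathsf r^2}$ is then handled by $\|f(\cdot+h)-f\|_{L^2}\le|h|\|\nabla f\|_{L^2}$.

For the other two terms, let $\hat z:=\sqrt Nz/|z|$. Cauchy–Schwarz along rays gives
$$\int e^{-c(|z|-\sqrt N)^2}|f(z)-f(\hat z)|^2d^2z\lesssim\|\nabla f\|_{L^2}^2\int_0^\infty e^{-c(s-\sqrt N)^2}\Big|\log\frac s{\sqrt N}\Big|\,s\,ds\lesssim\|\nabla f\|^2_{L^2}.$$
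Replacing $z,z'$ by $\hat z,\hat z'$ in the bracket of (A.2) costs only a power of $t$. After the radial integrations, it remains to bound
$$\iint_{|z|=|z'|=\sqrt N}(f(z)-f(z'))^2\Big(\frac1{|z-z'|^2}+\frac1{\sqrt N\langle y\rangle\langle y'\rangle}\Big)|dz||dz'| .$$
The first part is the squared $\dot H^{1/2}$ seminorm on the circle. It is scale invariant, and it is $\lesssim\|\nabla f\|^2_{L^2}$ by the trace theorem.

For the second part, let $\bar f$ be the average of $f$ on the circle. On the circle, $\|\langle y\rangle^{-1}\|_{L^1}\lesssim\log N$ and $\|\langle y\rangle^{-1}\|_{L^2}\lesssim1$. The embedding $H^{1/2}\subset L^4$ gives $\|f-\bar f\|_{L^4}^2\lesssim N^{1/4}\|\nabla f\|_{L^2}^2$. Hence the second part is $O(N^{-1/4}\log N)\|\nabla f\|_{L^2}^2$. ∎

## References

[1] A. S. Bandeira, R. van Handel, *Sharp nonasymptotic bounds on the norm of random matrices with independent entries*, Ann. Probab. 44 (2016).

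[2] A. Borodin, C. D. Sinclair, *The Ginibre ensemble of real random matrices and its scaling limits*, Comm. Math. Phys. 291 (2009).

[3] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[4] G. Cipolloni, L. Erdős, O. Kolupaiev, *The eigenvalues of i.i.d. matrices are hyperuniform*, arXiv:2602.17628.

[5] G. Cipolloni, L. Erdős, O. Kolupaiev, *Perimeter law for eigenvalues of complex i.i.d. matrices*, arXiv:2612.33225.

[6] G. Cipolloni, L. Erdős, D. Schröder, *Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices*, Comm. Pure Appl. Math. 76 (2023).

[7] G. Cipolloni, L. Erdős, D. Schröder, *Fluctuation around the circular law for random matrices with real entries*, Electron. J. Probab. 26 (2021), arXiv:2002.02438.

[8] G. Cipolloni, L. Erdős, D. Schröder, *Mesoscopic central limit theorem for non-Hermitian random matrices*, Probab. Theory Related Fields 188 (2024).

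[9] P. J. Forrester, T. Nagao, *Eigenvalue statistics of the real Ginibre ensemble*, Phys. Rev. Lett. 99 (2007).

[10] A. Guionnet, M. Maïda, *A Fourier view on the R-transform and related asymptotics of spherical integrals*, J. Funct. Anal. 222 (2005).

[11] A. M. Khorunzhy, B. A. Khoruzhenko, L. A. Pastur, *Asymptotic properties of large random matrices with independent entries*, J. Math. Phys. 37 (1996).

[12] A. Knowles, J. Yin, *Anisotropic local laws for random matrices*, Probab. Theory Related Fields 169 (2017).

[13] P. Kopel, *Linear statistics of non-Hermitian matrices matching the real or complex Ginibre ensemble to four moments*, arXiv:1510.02987.

[14] M. Levi, J. Marzo, J. Ortega-Cerdà, *Linear statistics of determinantal point processes and norm representations*, arXiv:2311.03204.

[15] S. O'Rourke, D. Renfrew, *Central limit theorem for linear eigenvalue statistics of elliptic random matrices*, J. Theoret. Probab. 29 (2016).

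[16] B. Rider, B. Virág, *The noise in the circular law and the Gaussian free field*, Int. Math. Res. Not. (2007).

[17] M. Rudelson, R. Vershynin, *The Littlewood–Offord problem and invertibility of random matrices*, Adv. Math. 218 (2008).

[18] M. Rudelson, R. Vershynin, *Delocalization of eigenvectors of random matrices with independent entries*, Duke Math. J. 164 (2015).

[19] K. Schnelli, Y. Xu, *Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices*, Comm. Math. Phys. 393 (2022).

[20] H.-J. Sommers, W. Wieczorek, *General eigenvalue correlations for the real Ginibre ensemble*, J. Phys. A 41 (2008), arXiv:0806.2756.

[21] T. Tao, V. Vu, *Random matrices: the circular law*, Commun. Contemp. Math. 10 (2008).

[22] T. Tao, V. Vu, *Random matrices: universality of ESDs and the circular law*, with an appendix by M. Krishnapur, Ann. Probab. 38 (2010).

[23] T. Tao, V. Vu, *Random matrices: universality of local spectral statistics of non-Hermitian matrices*, Ann. Probab. 43 (2015).
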